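# Einstein metrics on manifolds with a torus action of cohomogeneity two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed simply connected manifold of dimension $n\ge5$ with an effective action of $T^{n-2}$ has an invariant Einstein metric of positive scalar curvature, provided its isotropy circles are in general position. It follows that every closed simply connected 5-manifold with torsion-free homology, spin or not, is Einstein, and that its Einstein moduli space has infinitely many components when $b_2>0$. The same holds for simply connected 6-manifolds with a $T^4$-action.

## Introduction

Let $T^k$ act effectively on a closed simply connected manifold of dimension $n=k+2\ge5$. The orbit space is a polygon, and the manifold is determined by the cyclic sequence $v_1,\dots,v_m\in\mathbb Z^k$ of generators of the stabilizers of the edges [KMP, Oh1, Oh2]. We denote it by $M(v)$.

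For $k=3$, van Coevering [vC] attached such data to toric 3-Sasaki 7-manifolds and obtained infinitely many Sasaki–Einstein metrics on $\#b(S^2\times S^3)$ for odd $b\ge3$. Futaki, Ono and Wang [FOW], extending [WZ], proved that $M(v)$ is Sasaki–Einstein whenever the $v_i$ are the vertices of a convex polygon in an affine plane. This gives every $b$ [CFO]; see also [Ko]. Such data are special, and the manifolds are always spin. We show that an Einstein metric requires neither the plane nor the convexity, in any dimension $n\geq5$.

Say that the data are in *general position* if no two of the $v_i$ are parallel and any three consecutive ones are linearly independent.

**Theorem 1.** *Let $k\ge3$ and let $v$ be in general position. Then $M(v)$ has a $T^k$-invariant metric with $\operatorname{Ric}=(n-1)g$. Its volume is at most $C_n/|\det(v_{i_1},\dots,v_{i_k})|$ for any $k$ independent vectors among the $v_i$.*

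**Theorem 2.** *Let $M$ be a closed simply connected 5-manifold with torsion-free homology, or a closed simply connected 6-manifold admitting an effective $T^4$-action. Then $M$ has an Einstein metric of positive scalar curvature. If $b_2(M)>0$, the moduli space of Einstein structures on $M$ has infinitely many components.*

**Theorem 3.** *For every $n\ge5$ and $b\ge1$ there are both spin and non-spin closed simply connected Einstein $n$-manifolds with positive scalar curvature, $b_2=b$, and an effective isometric $T^{n-2}$-action. For every $m\ge4$ the 2-connected manifold $\#_{j=1}^{m-3}\,j\binom{m-2}{j+1}(S^{j+2}\times S^{m-j})$ has an Einstein metric of positive scalar curvature.*

To our knowledge, the only non-spin simply connected closed 5-manifolds previously known to be Einstein are $SU(3)/SO(3)$ and the nontrivial $S^3$-bundle over $S^2$ [HSY]. Explicit metrics with $k=3$ and $m=4$ appear in [HSY, CLPP]. Positive Ricci curvature on the manifolds of Theorem 2 is treated in [CG]. In dimension four, positive Einstein metrics with large $b_2$ were recently constructed by Ozuch [Oz], Li and Sun [LS2], Broder and Lafuente (see [CS]), and Chu and Stern [CS], the last by a variational method for the total scalar curvature.

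The reduction to harmonic maps with prescribed singularities comes from general relativity [We, KWY], and was applied to gravitational instantons in [LS1]. In our setting the harmonic map maximizes a concave functional. We minimize that maximum over the conformal polygon and the orbit volume function. Two facts make this work. Inserting a short edge, whose vector is outside the plane of its neighbours, lowers the value. And each $v_i$ defines a conformal metric of nonnegative curvature in which the $i$-th edge is convex, which gives a priori estimates.

Sections 1 and 2 set up the equations and the functional. Section 3 treats the insertion of an edge. Sections 4 and 5 construct and estimate approximate solutions, and Section 6 proves Theorem 1. Section 7 deduces the other theorems.

## 1. The reduced Einstein equations

### 1.1. Isotropy data

Let $D$ be the unit disc and $y=(1-|z|^2)/2$. Near a boundary point we also use a half-plane coordinate $x+iy$. Derivatives and areas are Euclidean unless stated otherwise.

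A *marking* $\tau$ divides $\partial D$ into open arcs $I_i$, the *edges*, separated by *corners*. Let $r$ be the distance to the nearest corner, and $h_i$ the harmonic measure of $I_i$. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$. The exponent $\alpha>0$ may decrease from line to line. Put $\kappa=1-1/k$.

We assume that the $v_i$ span $\mathbb R^k$, are in general position, and that each adjacent pair extends to a basis of $\mathbb Z^k$. Then $M(v)$ is obtained from $\bar D\times\mathbb R^k/2\pi\mathbb Z^k$ by collapsing the circle of $v_i$ over $\bar I_i$.

### 1.2. The symmetric space

Let $\mathcal P$ be the space of positive definite matrices of determinant one, with $|d\Phi|^2=\frac14\operatorname{tr}(\Phi^{-1}d\Phi)^2$. It has nonpositive curvature. The function $\log\operatorname{tr}\Phi$ is strictly convex, Lipschitz, and comparable to $1+\operatorname{dist}(\Phi,\mathrm{Id})$.

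The functions $\beta_i=\log|v_i|_\Phi$ and $\log|\eta|_{\Phi^{-1}}$, for a covector $\eta$, are multiples of Busemann functions, hence convex. The gradient $X_i$ of $\beta_i$ is given by $\Phi^{-1}X_i=2(\pi_i-1/k)$, where $\pi_i$ is the $\Phi$-orthogonal projection onto $v_i$. Thus
$$|X_i|^2=\kappa,\qquad |X_i-X_l|^2\le2.\tag{1.1}$$
The Hessian of $\beta_i$ is bounded and annihilates $X_i$.

For two maps $\Phi,\Psi$ into $\mathcal P$, put $\xi=\exp_\Phi^{-1}\Psi$, $\mathsf d=|\xi|$, and
$$\mathcal R=|d\Psi|^2-|d\Phi|^2-2\langle d\Phi,\nabla\xi\rangle,\qquad\mathcal K=\Psi^{-1}d\Psi-\Phi^{-1}d\Phi .$$
We measure $\mathcal K$ with $\Phi$. Along the geodesic homotopy $\Psi_t$, the field $d\Psi_t$ is a Jacobi field, so its norm is convex. Therefore
$$\mathcal R\ge|\nabla\mathsf d|^2,\qquad\mathcal R\ge(|d\Psi|-|d\Phi|)^2,\qquad\mathcal R(\Phi,\Psi_t)\le t\,\mathcal R(\Phi,\Psi).\tag{1.2}$$
Solving the Jacobi equation in root spaces shows that $\mathcal R\approx|\mathcal K|^2$ where $\mathsf d$ is bounded.

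Given a weight $\rho>0$, let $L=\rho^{-1}\operatorname{div}(\rho\nabla\,\cdot)$, and let $\mathcal T\Phi=\rho^{-1}\operatorname{div}(\rho\,d\Phi)$ be the weighted tension. For $h=\Phi^{-1}\Psi$ we have $dh=\mathcal K^*h$, and Mazur's identity reads
$$L\operatorname{tr}h=\operatorname{tr}(\mathcal K^*h\mathcal K)+\operatorname{tr}\big(h\,\rho^{-1}\operatorname{div}(\rho\mathcal K)\big).\tag{1.3}$$
By Cauchy–Schwarz, $L\log\operatorname{tr}h\ge-2(|\mathcal T\Phi|+|\mathcal T\Psi|)$.

### 1.3. The equations

Consider $g=e^{2w}|dz|^2+G$, where $G=\rho^{2/k}\Phi$ is the metric on the orbits. Put
$$V=-\Delta\rho/\rho,\qquad u=2w+\kappa\log\rho,\qquad Q=\rho_{zz}-u_z\rho_z+\rho\langle\Phi_z,\Phi_z\rangle .$$
The Ricci tensor has no mixed part. On the orbits it is $-\frac12e^{-2w}G\rho^{-1}\operatorname{div}(\rho G^{-1}\nabla G)$. On the base it is $\operatorname{Ric}_D-\operatorname{Hess}\log\rho-\frac14\operatorname{tr}(G^{-1}dG\otimes G^{-1}dG)$. Hence $\operatorname{Ric}=(\lambda/k)g$ is equivalent to
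$$V=\lambda e^{2w},\qquad\mathcal T\Phi=0,\qquad Q=0,\tag{1.4}$$
$$-\Delta u=|d\Phi|^2+V/k.\tag{1.5}$$

Let $\sigma$ be the inward normal derivative of $\rho$ on $\partial D$. Set $\gamma_i=\kappa\log\rho-\beta_i=\log(\rho/|v_i|_G)$ and $\omega_i=w+\gamma_i$. The cone angles are $2\pi$ when
$$\omega_i=\log\sigma\quad\text{on }I_i.\tag{1.6}$$

Finally let $\Theta_i=d\Phi-X_i\otimes d\log\rho$ and $e_i=|\Theta_i|^2$, so that $d\gamma_i=-\langle X_i,\Theta_i\rangle$. Expanding, and using only (1.5), we get
$$-2\Delta\omega_i=e_i+V+2L\beta_i,\qquad L\beta_i=\operatorname{Hess}\beta_i(\Theta_i,\Theta_i)+\langle X_i,\mathcal T\Phi\rangle,\tag{1.7}$$
$$Q=\rho_{zz}-2(\omega_i)_z\rho_z+\rho\langle\Theta_i(\partial_z),\Theta_i(\partial_z)\rangle.\tag{1.8}$$

## 2. Harmonic maps with prescribed singularities

A *subpolygon* is a subset of the $v_i$ that spans $\mathbb R^k$, with the induced cyclic order. Sections 2.1 and 2.2 apply to any subpolygon.

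### 2.1. Admissible maps

A probability density $\mu$ on $D$ is *regular* if $\int\mu\log\mu<\infty$ and $\mu\lesssim y^{\alpha-1}$ near $\partial D$. Let $\rho$ be its Green potential, so $-\Delta\rho=\mu=V\rho$. Then $\rho$ is continuous and $\sigma>0$. Near $\partial D$ it is $C^{1,\alpha}$, and
$$|\nabla(\rho/y)|\lesssim y^{\alpha-1},\qquad L\rho^\alpha\gtrsim y^{\alpha-2}.\tag{2.1}$$
The *fluxes* $\ell_i=\int_{I_i}\sigma=\int h_i\,d\mu$ have sum one.

Rotating the half-plane about its boundary turns $L$ into a uniformly elliptic operator on $\mathbb R^3$, and the axis has zero capacity. So the local supremum estimate and the weak Harnack inequality apply up to $\partial D$. Errors $O(y^{\alpha-2})$ are absorbed by adding $C\rho^\alpha$. Adding $\epsilon\log\rho$ shows that a subsolution which is $o(\log1/y)$ is locally bounded above. Integration by parts in $y$ gives
$$\int y^{\alpha-1}\mathsf d\lesssim\bar{\mathsf d}+\Big(\int\rho|\nabla\mathsf d|^2\Big)^{1/2},\tag{2.2}$$
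where $\bar{\mathsf d}$ is the mean of $\mathsf d$ over $|z|\le\frac12$.

A *model* $\Phi_p$ at $p\in\partial D$ is the unimodular multiple of one of the following.

- At $p\in I_i$, it is $\operatorname{diag}(y^2,1,\dots,1)$, in a basis beginning with a multiple of $v_i$.
- At a corner, it is $\operatorname{diag}(r-x,r+x,1,\dots,1)$, in a basis beginning with multiples of the vectors of the edges $x>0$ and $x<0$.

These come from flat metrics. They solve (1.4) and (1.5) with $\lambda=0$, $\rho=y$, and $u_p=\kappa\log y$ or $u_p=\kappa\log y-\log r$ respectively. Patch the inverses of models by a partition of unity and normalize the determinant. This gives a map $\Phi_\tau$, equal to a model near each corner, with $|\mathcal T\Phi_\tau|\lesssim y^{\alpha-2}$ near $\partial D$.

A map $\Phi\in H^1_{loc}$ is *admissible* if it is at bounded distance from $\Phi_\tau$ and, near $\partial D$, is $C^1$ with $|\mathcal K(\Phi_\tau,\Phi)|\lesssim y^{\alpha-1}$. This does not depend on the choices made.

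In the basis of a model put $H=\Phi_p^{-1/2}\Phi\Phi_p^{-1/2}$ and $J_p=\Phi_p^{-1}d\Phi_p$. In the corresponding orthonormal frame, $dH=\mathcal K^tH+\frac12[J_p,H]$. Taking symmetric and skew parts gives
$$|dH|+|[J_p,H]|\lesssim|\mathcal K|.\tag{2.3}$$
So for an admissible map, $H$ is Hölder up to the boundary, and on $I_i$ the row of $v_i$ has no off-diagonal entries.

**Lemma 2.1.** *Let $\mu$ be regular, let $\mathcal T\Phi=0$ near $\partial D$, and let $\Phi$ be at bounded distance from $\Phi_\tau$. Then $\Phi$ is admissible. This holds locally along $\partial D$, with uniform constants. If $\mu=0$ near $\partial D$, then $e_i\lesssim y^{-2}(1-h_i)^{3/2}$ there.*

*Proof.* We follow the usual method for maps into convex balls [GH]. Fix a model at $p$. Let $\psi=\operatorname{tr}H-k\approx|H-\mathrm{Id}|^2$, with supremum $M$ on the half-disc $B_t(p)$. By (1.3) and (2.1), $\tilde\psi=\psi+C\sqrt M\rho^\alpha$ satisfies $L\tilde\psi\gtrsim|\mathcal K|^2$.

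We claim that for some small $\theta>0$, if $t^\alpha\le\theta\sqrt M$, then a model with the same $J_p$ has $\psi\le(1-\theta)M$ on $B_{t/8}$. Suppose the given model fails. By the weak Harnack inequality, $\sup\tilde\psi-\tilde\psi$ has mean $o(M)$ on $B_{t/2}$ as $\theta\to0$. Testing against a cutoff shows that $t^2|\mathcal K|^2$ has mean $o(M)$ on $B_{t/4}$.

Distinct diagonal entries of $J_p$ differ by at least $c/t$. So (2.3) and the Poincaré inequality give a constant unimodular $H_1$, commuting with $J_p$, such that $|H-H_1|^2$ has mean $o(M)$. It defines a new model, for which the supremum estimate gives $\psi=o(M)$ on $B_{t/8}$. This proves the claim.

By iteration, $\Phi$ is within $Ct^\alpha$ of a model on $B_t$. Interior estimates and interpolation give $y|\mathcal K|\lesssim t^\alpha$ there. Near a corner, apply this at the corner and, after rescaling, at the nearest edge point. We obtain $y|\mathcal K|\lesssim\min(r^\alpha,(y/r)^\alpha)\le y^{\alpha/2}$.

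For the last assertion, rescale so that $r\approx1$ and write $G=e^{2a}(d\theta_1+A\cdot d\theta')^2+G'$. Then $e_i\approx|\nabla G'|^2+y^2|\nabla A|^2$, and the equations give
$$\operatorname{div}(\rho\nabla G')=O(\rho e_i),\qquad\operatorname{div}(\rho e^{2a}G'^{-1}\nabla A)=0,\qquad e^{2a}\det G'=\rho^2 .$$
Suppose $e_i\lesssim y^{2\alpha-2}$ with $\alpha<\frac12$. Since $\rho/y$ is smooth, $\Delta_{\mathbb R^3}G'=O(y^{2\alpha-2})$ and $\Delta_{\mathbb R^5}A=O(y^{2\alpha-3})$. These equations hold across the axes, because $G'$ is bounded and $A=O(y^{\alpha-1})$. Differentiating the Newton potentials gives $e_i\lesssim y^{4\alpha-2}$. Finitely many steps give $e_i\lesssim y^{-1/2}$. Since $1-h_i\approx y/r$ near $I_i$, we are done. ∎

### 2.2. The functional

For admissible $\Phi$ we have $|d\Phi|^2-|d\Phi_p|^2=O(y^{\alpha-2})$. So there is a unique $f_\Phi$ such that $f_\Phi-u_p$ is bounded near each $p$ and
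$$-\Delta f_\Phi=|d\Phi|^2,\qquad f_\Phi+\kappa\log y-2\beta_i\to0\ \text{ on }I_i .$$
Let $u$ be the sum of $f_\Phi$, the harmonic extension of $(2-\kappa)\log\sigma$, and the Green potential of $V/k$. This defines $w$ so that (1.5) and (1.6) hold. Put
$$\begin{aligned}\mathcal F(\tau,\mu,\Phi)&=\int\log\frac{\mu}{\rho e^{2w}}\,d\mu\\&=\int\mu\log\mu-\frac1k\int\log\rho\,d\mu-(2-\kappa)\oint\sigma\log\sigma-\int f_\Phi\,d\mu-\frac1k .\end{aligned}\tag{2.4}$$
This is conformally invariant. Its derivative in $\mu$ is $\log(\mu/\rho e^{2w})$, up to a constant. Replacing $v_i$ by $e^{c_i}v_i$ subtracts $2\sum c_i\ell_i$.

Green's formula gives
$$\mathcal F(\Psi)-\mathcal F(\Phi)=-\int\rho\big(|d\Psi|^2-|d\Phi|^2\big)-2\sum_i\int_{I_i}\sigma\big(\beta_i(\Psi)-\beta_i(\Phi)\big).\tag{2.5}$$
On $I_i$ both matrices $H$ split off $v_i$, so in the limit $\beta_i$ is affine along the geodesic joining them. Hence $\mathcal F$ is concave along geodesic homotopies. Also $\rho\,\partial_y\Phi-\sigma X_i\to0$. So when we integrate by parts, the boundary terms cancel and
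$$\mathcal F(\Psi)-\mathcal F(\Phi)=2\int\rho\langle\mathcal T\Phi,\xi\rangle-\int\rho\,\mathcal R .\tag{2.6}$$
In particular, an admissible map with $\mathcal T\Phi=0$ is a maximizer.

### 2.3. Smoothness

**Proposition 2.2.** *Let $\tau$ be a marking for the full data, $\mu$ regular and $\Phi$ admissible. If (1.4) holds, then $g$ extends to a smooth invariant Einstein metric on $M(v)$.*

*Proof.* The metric is smooth over $D$ by elliptic regularity. Near an edge point, $u-u_p$ has gradient $O(y^{\alpha-1})$. Near a corner this holds for $u-u_p-c\arg z$, with some constant $c$. Rescale at the corner and pass to the limit in $Q=0$. The map tends to a model and $\rho$ to a multiple of $y$, so $c=0$.

Use the coordinates $(x,ye^{i\theta_1},\theta')$ at an edge and $(\sqrt{r-x}\,e^{i\theta_1},\sqrt{r+x}\,e^{i\theta_2},\theta')$ at a corner. By (2.3) and (1.6), $g$ is $C^\alpha$ and $|\partial g|\lesssim\operatorname{dist}(\cdot,Z)^{\alpha-1}$. Here $Z$ is the union of the singular orbits, which has codimension two.

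Harmonic coordinates are $C^{1,\alpha}$. Scaled interior estimates away from $Z$ show that they are also $W^{2,2}$. In these coordinates $g\in C^\alpha\cap W^{1,2}$, and off $Z$ it solves a system $\Delta_gg_{ab}=O(1+|\partial g|^2)$ with smooth nonlinearity. Since $Z$ has zero capacity, $g$ is a weak solution everywhere. Continuous weak solutions of such systems are smooth [Gi]. The torus acts by isometries, hence smoothly in the harmonic atlas. That atlas is $C^1$-compatible with the original one, so it gives an equivariantly diffeomorphic manifold. ∎

## 3. Inserting an edge

Let $\mathcal F(\tau,\mu)$ be the supremum of $\mathcal F(\tau,\mu,\Phi)$ over admissible maps. Let $F_0$ be the infimum of $\mathcal F(\tau,\mu)$ over all subpolygons, all markings, and all compactly supported regular $\mu$.

**Lemma 3.1.** *For any $k$ independent vectors, $F_0\le C_k-\frac2k\log|\det(v_{i_1},\dots,v_{i_k})|$.*

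*Proof.* Take these vectors as the subpolygon. A unimodular change of basis and a common rescaling reduce us to the standard basis, and account for the determinant. Take equal edges, a smooth radial $\mu$, and a diagonal $\Phi_\tau$. For diagonal maps, $\mathcal T\Phi=0$ is the linear system $L\beta_i=0$. We have $\int\rho\,L\beta_i(\Phi_\tau)=1/k-\ell_i=0$. So (2.2), the Lax–Milgram lemma and the supremum estimate give a solution at bounded distance from $\Phi_\tau$. By Lemma 2.1 and (2.6), $\mathcal F(\tau,\mu)$ is finite. ∎

For the rest of this section, fix a marked subpolygon and a regular, locally bounded $\mu$ that is continuous and positive on some open set. Let $\Phi$ be admissible with $\mathcal T\Phi=0$.

Let $\mathcal A$ be the group of $A\in SL(k,\mathbb R)$ with $Av_i=a_iv_i$, $a_i>0$, for all vectors of the subpolygon. The maps $\Phi^A=A^t\Phi A$ are admissible and harmonic. For every regular $\mu'$,
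$$\mathcal F(\tau,\mu',\Phi^A)=\mathcal F(\tau,\mu',\Phi)-2\sum\ell_i'\log a_i .\tag{3.1}$$
Since $\Phi$ and $\Phi^A$ both maximize for $\mu$, we have $\sum\ell_i\log a_i=0$.

**Lemma 3.2.** *There are a compact $D_1\subset D$ and a constant $C$ such that every $\Psi\in H^1_{loc}$ satisfies $\bar{\mathsf d}(\Phi^A,\Psi)\le1+C\int_{D_1}\mathcal R(\Phi^A,\Psi)$ for some $A\in\mathcal A$.*

*Proof.* Choose $A$ minimizing $\bar{\mathsf d}$. We may assume $A=\mathrm{Id}$. It remains minimizing along the geodesic from $\Phi$ to $\Psi$. If the lemma fails, (1.2) gives maps $\Psi_j$ at mean distance one from both $\Phi$ and its orbit, with $\mathcal R(\Phi,\Psi_j)\to0$ in $L^1_{loc}$. They have locally bounded energy. A limit $\Psi$ has $\mathcal R=0$ by lower semicontinuity.

Then $\mathcal K=0$, so $h=\Phi^{-1}\Psi$ is constant. It is positive and self-adjoint for every $\Phi(z)$. Letting $z\to I_i$ in $|hv_i|_\Phi\lesssim|v_i|_\Phi$ shows that $hv_i$ is parallel to $v_i$. So $h^{1/2}\in\mathcal A$ and $\Psi$ lies in the orbit, a contradiction. ∎

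**Proposition 3.3.** *We have $F_0\le\mathcal F(\tau,\mu,\Phi)$. The inequality is strict if the subpolygon is proper.*

*Proof.* Let $\delta>0$ be small, and let $\ell_i'=\ell_i+O(\delta)$ have sum one. Cut $\mu$ off very near $\partial D$, and add a smooth density of size $O(\delta)$ supported where $\mu$ is positive. The $h_i$ are independent on every open set, so we can obtain a compactly supported $\mu'$ with fluxes $\ell_i'$. Then $\rho'-\rho=O(\delta)$ in $C^{1,\alpha}$, and
$$\mathcal F(\tau,\mu',\Phi)\le\mathcal F(\tau,\mu,\Phi)+C\delta,\qquad\rho'|\mathcal T'\Phi|\lesssim\delta y^{\alpha-1}.$$

First take $\ell'=\ell$. Given an admissible $\Psi$, choose $A$ by Lemma 3.2. By (2.6) and (2.2),
$$\mathcal F(\tau,\mu',\Psi)\le\mathcal F(\tau,\mu',\Phi^A)+C\delta(1+\bar{\mathsf d})-\tfrac12\int\rho'\mathcal R\le\mathcal F(\tau,\mu,\Phi)+C\delta .$$
This proves the first assertion.

Now suppose some vectors are omitted between adjacent edges $I_a$ and $I_b$. By general position one of them, $v_c$, is outside the span of $v_a$ and $v_b$. Extend $v_a,v_b$ to a basis taken from the subpolygon. Choose a member $v_l$, with $l\ne a,b$, whose dual covector $\eta$ has $\eta(v_c)\ne0$. Take $\ell_b'=\ell_b+\delta$ and $\ell_l'=\ell_l-\delta$, leaving the other fluxes unchanged.

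Put the corner at $0$, with $I_b$ on the positive axis. Form $\tau'$ by assigning $v_c$ to the initial arc $I_c\subset I_b$ with $\int_{I_c}\sigma'=\delta$.

Let $\Psi$ be admissible for $\tau'$, and choose $A$ by Lemma 3.2. Repeat the derivation of (2.6) on $\{y>t\}$. The boundary terms cancel except over $I_c$. So, up to $o(1)$ as $t\to0$,
$$\begin{aligned}\mathcal F(\tau',\mu',\Psi)-\mathcal F(\tau,\mu',\Phi^A)={}&\int_{y>t}\rho'\big(2\langle\mathcal T'\Phi^A,\xi\rangle-\mathcal R\big)\\&+2\int_{I_c}\sigma'\big[\langle X_b,\xi\rangle-\beta_c(\Psi)+\beta_b(\Phi^A)\big]_{y=t}.\end{aligned}$$
By (1.1) and the convexity of $\beta_c$, the bracket is at most $\sqrt2\,\mathsf d-\log(|Av_c|_G/|Av_b|_G)$. Near the corner $|\eta|_{G^{-1}}$ is bounded, so $|Av_c|_G\gtrsim a_l$. Also $|Av_b|_G\lesssim a_bt/\sqrt x$. The logarithm therefore contributes at most
$$2\delta\log t-\delta\log\delta-2\delta\log(a_l/a_b)+C\delta .$$

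On the rectangle $S=I_c\times(t,\delta)$ use $\mathsf d(x,y)\le\mathsf d(x,\delta)+\int_y^\delta|\partial_y\mathsf d|$. The term $2\sqrt2\int_{I_c}\sigma'\mathsf d$, together with the tension term over $S$, is then at most
$$C\int_{I_c}\mathsf d(x,\delta)+\int_S(2\sqrt2\,\sigma'+Cy^\alpha)|\partial_y\mathsf d| .$$
Since $\rho'=\sigma'y(1+O(y^\alpha))$, Young's inequality bounds the second integral by $\int_S\rho'\mathcal R+2\delta\log(\delta/t)+C\delta$. The Poincaré inequality along a chain of dyadic squares bounds the first by $C\delta\bar{\mathsf d}+C\delta^{1/2}(\int_{y>\delta}\rho'\mathcal R)^{1/2}$. The tension term outside $S$ is estimated as in (2.2).

Add these estimates. The terms in $\log t$ cancel, and those in $A$ cancel by (3.1). The remaining integral of $\mathcal R$ absorbs $C\delta\bar{\mathsf d}$ by Lemma 3.2. We obtain
$$\mathcal F(\tau',\mu',\Psi)\le\mathcal F(\tau,\mu,\Phi)+\delta\log\delta+C\delta,$$
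with $C$ independent of $\Psi$ and $\delta$. Take $\delta$ small. ∎

## 4. Approximate solutions

We confine $\mu$ to a disc $B_R=\{|z|\le R\}$, and add two terms that will disappear in the limit.

**Proposition 4.1.** *For each $j\geq2$ there are $R\in(1-1/j,1)$, a marked subpolygon, a regular $\mu$, an admissible $\Phi$, and numbers $\lambda,s>0$ and $c_i\ge0$ with the following properties. Here $w$ is defined using the vectors $e^{c_i}v_i$.*

1. *$V=\lambda(\operatorname{tr}\Phi)^se^{2w}1_{B_R}$ and $\mathcal T\Phi=\frac s2V\operatorname{grad}\log\operatorname{tr}$.*
2. *$\limsup_j\log\lambda\le F_0$, and $c_i=0$ if $\ell_i\ge1/j$.*
3. *The product of $s$ with the hyperbolic diameter of $B_R$, or with the oscillation of $\log\rho$ on any hyperbolic unit disc, is at most $1/j$.*
4. *We have*
$$zQ=\frac{R(1-R^2)}{8\pi}\int_{|\zeta|=R}\frac{\mu(\zeta)\,|d\zeta|}{(z-\zeta)(1-\bar\zeta z)} .\tag{4.1}$$

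*Proof.* Let $(\tau^0,\mu^0)$ be the $j$-th term of a minimizing sequence for $F_0$, with finite value. Fix its subpolygon, and take $R$ with $\operatorname{supp}\mu^0\subset B_R$. For $\mu$ supported in $B_R$ and $0<\epsilon\le1$, put
$$N=\int\log\operatorname{tr}\Phi\,d\mu,\qquad\mathcal F_\epsilon(\tau,\mu)=\sup_\Phi\big(\mathcal F(\tau,\mu,\Phi)-\epsilon N^2\big).$$

*The maximum.* First maximize among maps equal to $\Phi_\tau$ outside a disc $B_t$. Inequalities (1.2) and (2.2), formula (2.6) and the penalty bound $\mathsf d(\Phi_\tau,\Phi)$ in the weighted $H^1$ norm, independently of $t$. The maximizer solves the second equation in (1) with $s=2\epsilon N$.

By (1.3) and the supremum estimate, $\mathsf d$ is uniformly bounded. Here the term $sV$ is absorbed using $L\log\rho=-V$. A limit as $t\to1$ is admissible by Lemma 2.1. By (2.6) and the strict convexity of $N$, it is the unique maximizer. The same formula shows that under the variations used below it moves continuously in $H^1_{loc}$, with uniform admissibility constants. Thus $\mathcal F_\epsilon$ can be differentiated with $\Phi$ held fixed.

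*The minimum.* Since $\sup\rho\lesssim1+\int\mu\log^+\mu$, we have
$$\mathcal F(\tau,\mu,\Phi_\tau)-N(\Phi_\tau)^2\ge\tfrac12\int\mu\log\mu-C(\tau),$$
where $C(\tau)$ is bounded on compact sets of markings. Also $\ell_i\approx|I_i|$ for fixed $R$. Choose a smooth nonincreasing $\mathsf B\ge0$, vanishing above $\min_i(1/j,\ell_i^0)$, such that $\sum\mathsf B(\ell_i)-C(\tau)\to\infty$ when an edge shrinks.

The sublevel sets of $\mathcal F_\epsilon+\sum\mathsf B(\ell_i)$ then have bounded entropy and markings in a compact set, uniformly in $\epsilon$. Nearby markings are identified by diffeomorphisms that fix $B_R$ and are holomorphic near $\partial D$. In (2.4) the entropy is weakly lower semicontinuous. The other terms, and $N$, are continuous on these sets by uniform integrability. Hence a minimizer $(\tau,\mu)$ exists, with value at most $\mathcal F(\tau^0,\mu^0)$.

Its maximizer $\Phi$ has $\mathcal F(\Phi)\ge\epsilon N^2-C$. Testing with the midpoint of $\Phi$ and $\Phi_\tau$ gives $\frac12\epsilon N^2-\frac14\epsilon(N+C)^2\le C$. So $\epsilon N^2$ is bounded and $s\to0$ as $\epsilon\to0$. Fix $\epsilon$ so that (3) holds.

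Put $c_i=-\frac12\mathsf B'(\ell_i)$. Varying $\mu$ towards arbitrary bounded probability densities gives the first equation in (1). Integrating its logarithm gives
$$\log\lambda=\mathcal F(\tau,\mu,\Phi)-2\sum c_i\ell_i-2\epsilon N^2\le\mathcal F(\tau^0,\mu^0),$$
which proves (2).

We recall the Brezis–Merle inequality [BM]: if $\phi$ is the logarithmic potential of a positive measure of mass $a$, with $-\Delta\phi$ equal to that measure, then $e^\phi$ is locally bounded in $L^p$ for $pa<4\pi$. Applied to (1.5) on small discs, it gives $\mu\in L^p$ for all $p$. So $\rho,\Phi,u\in W^{2,p}_{loc}$.

*Moving the corners.* Let $Y$ be a vector field holomorphic on $\mathbb C^*$ and tangent to the unit circle. Let $\chi$ be a cutoff, equal to zero near $B_R$ and one near $\partial D$. Moving $\tau$ by the flow of $\chi Y$ is equivalent to varying the inverse of the flat metric by a trace-free tensor $b^{pq}$, corresponding to $Y\bar\partial\chi$.

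Keep $\mu$ and $\Phi$ fixed. The variations of (1.5) and (1.6) are
$$-\Delta\dot u=\partial_p(b^{pq}u_q)+\partial_p\partial_qb^{pq}+b^{pq}\langle\Phi_p,\Phi_q\rangle-\frac{V\dot\rho}{k\rho},\qquad\dot u|_{\partial D}=(2-\kappa)\frac{\dot\sigma}{\sigma}.$$
Since $\oint\dot\sigma=0$, Green's formula gives
$$\dot{\mathcal F}=-\int\Big(\frac{\dot\rho}{k\rho}+\dot u\Big)d\mu=-\int b^{pq}\big(\rho_{pq}-\rho_pu_q+\rho\langle\Phi_p,\Phi_q\rangle\big).$$
The barrier is accounted for by the rescaled vectors. Hence $\operatorname{Re}\int QY\bar\partial\chi=0$.

On the other hand, differentiating $Q$ and using (1) and (1.5) gives
$$4\bar\partial Q=-\mu_z+\mu\,\partial_z\big(\tfrac1k\log\rho+u+s\log\operatorname{tr}\Phi\big)=\frac{\bar z}{2R}\,\mu\,|dz|\big|_{\partial B_R}.$$
So $Q$ is holomorphic for $R<|z|<1$. Taking $Y=izp(z)$, with $p$ a real trigonometric polynomial, shows that the Laurent coefficients of $z^2Q$ satisfy $q_{-l}=\bar q_l$. Thus $z^2Q$ extends across the unit circle and is real on it.

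After multiplication by $z$, the two sides of (4.1) have the same $\bar\partial$, are real on the circle, and vanish at $0$. They are therefore equal. ∎

**Corollary 4.2.** *For these solutions, $d\omega_i$ is continuous up to $I_i$ and is $O(1/r)$ near it. Its outward normal derivative satisfies $\partial_n\omega_i+1\ge0$.*

*Proof.* By Lemma 2.1 the last term in (1.8) is $O(y^{1/2}r^{-3/2})$. Solving (1.8) for $(\omega_i)_z$ gives the first statement. By (4.1), $z^2Q>0$ on the unit circle. In a half-plane coordinate this says $Q<0$ on the real axis, where (1.8) reads $Q=\frac12\sigma\,\partial_y\omega_i$. So $I_i$ is convex for the metric $e^{2\omega_i}|dz|^2$. ∎

## 5. A priori estimates

We consider the solutions of Proposition 4.1 for large $j$, and write $v_i$ for $e^{c_i}v_i$. A *frame* is any Möbius coordinate on $D$. In each frame put $\rho_*=\int y\,d\mu$.

An *interior box* is a disc $B(z,y/2)$, with energy $\int(|d\Phi|^2+V)$. A *boundary box* is a set $D\cap B(p,t)$ with $p\in I_i$ and $t\le r(p)/4$, with energy $\int(e_i+V)$. A box is *normalized* if its radius is bounded below. The energies are conformally invariant, and in a suitable frame any box is covered by boundedly many normalized ones. The constants below depend only on $k$, $m$ and that lower bound.

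**Proposition 5.1.** *There is $q\in(1,2)$ such that (1)–(3) hold in every frame.*

1. *All boxes have bounded energy.*
2. *$y(|\nabla\log\rho|+|d\Phi|+|\nabla w|)+y^2V\le C$, with uniform interior Hölder bounds on these gradients. Also $\rho(0)\approx\rho_*$.*
3. *On a normalized boundary box, $\omega_i-\log\rho_*$ is bounded in $W^{1,3/2}$, and $\|e^{2w}\|_{L^q}\lesssim e^{2w(0)}$. In particular $|v_i|_{G(0)}\approx e^{w(0)}$.*
4. *In some frame, $\rho_*\gtrsim1$.*

*Proof.* Let $E$ be the supremum of the energies of all boxes in all frames. It is finite for each $j$, by the invariant bound in Lemma 2.1. Since $\rho$ is a Green potential, we have $\rho\gtrsim\rho_*y$ and $\sigma\gtrsim\rho_*$, and $\int|\nabla\log\rho|^2\le C$ on interior boxes. By (1.7) and the smallness of $s$,
$$-\Delta\omega_i\approx e_i+V,\qquad L\gamma_i\le-\kappa V/2 .$$

*Step 1. Fluxes.* The Green function is $\lesssim y(\zeta)/|z-\zeta|$. Hence, among concentric arcs sweeping out normalized boxes, most have $\|\rho\|_{L^2}\lesssim\rho_*$ and $\|\Theta_i\|_{L^2}\lesssim\sqrt{1+E}$. Integrate $\rho L\gamma_i$ over the region cut off by such an arc. There is no flux through $I_i$, so
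$$\mu(\text{box})\lesssim\rho_*\sqrt{1+E}.\tag{5.1}$$
The same bound follows for $\int\sigma$ over the base of the box. Combine this with $\sigma\gtrsim\rho_*$ and Jensen's inequality. It follows that $\log\sigma$ has mean oscillation $\lesssim\log(2+E)$ on every arc whose length is $\lesssim$ its distance from the corners.

*Step 2. A Gauss–Bonnet inequality.* Choose a partition of unity with $\chi_i=1$ within distance $r/10$ of $I_i$, and with $|\nabla\chi_i|\lesssim1/r$. The gradients are supported in a set $S$ on which $y\gtrsim r$. Put $W=\sum\chi_i\,\partial_z\omega_i$, and note that $\omega_i-\omega_l=\beta_l-\beta_i$. For $\psi\in C^1(\bar D)$ vanishing at the corners, Stokes' theorem applied to $\psi W$ gives
$$\int\psi\sum\chi_i(-\Delta\omega_i)+\oint\psi\,\partial_n\omega=4\int W\bar\partial\psi+i\oint\psi\,d\log\sigma+O\Big(\int_S\frac{|\psi||d\Phi|}r\Big).\tag{5.2}$$
The corners contribute nothing, by Corollary 4.2. We take for $\psi$ the holomorphic function
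$$f=\Big(1+\sum_{\text{corners }p}\frac{p+z}{p-z}\Big)^{-1}.$$
It satisfies $\operatorname{Re}f\ge|f|^2\gtrsim r^2$, and $|f|\lesssim r$ on $S$. The set $S$ is covered by boundedly many interior boxes of each dyadic size. So the error term is $O(\sqrt E)$.

On an edge, $f=1/(1+i\varpi)$, where $\varpi$ runs monotonically through $\mathbb R$, with $|\varpi|\lesssim1/r$ and $|\varpi'|\approx r^{-2}$. Divide the edge into the arcs $T_l=\{\sinh l\le\varpi\le\sinh(l+1)\}$. Then $\int_{T_l}d\theta/r\lesssim1$. So $r$ is comparable to a constant on $T_l$, adjacent arcs have comparable lengths, and $|df|\approx e^{-|l|}d\theta/|T_l|$. If $\bar\sigma_i$ denotes the mean of $\log\sigma$ on $T_0$, Step 1 gives
$$\int_{I_i}|\log\sigma-\bar\sigma_i|\,|df|\lesssim\log(2+E)\sum_l(1+|l|)e^{-|l|}.\tag{5.3}$$
Since $f$ vanishes at both ends of each edge, this bounds $\oint f\,d\log\sigma$. The real part of (5.2) now gives
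$$\int\operatorname{Re}f\,\Big(V+\sum\chi_ie_i\Big)+\oint\operatorname{Re}f\,(\partial_n\omega+1)\lesssim1+\sqrt E .$$
Both terms on the left are nonnegative, and the frame was arbitrary. Hence $E\lesssim1+\sqrt E$, which proves (1).

Next take $\psi=f^2\varphi$ with $\varphi\in C^1(\bar D)$. Since $|f|^2\le\operatorname{Re}f$, and $|f|^2\lesssim|f'|$ on the circle, the same estimates give $|\int f^2W\bar\partial\varphi|\lesssim\|\varphi\|_{C^1}$. Solving the $\bar\partial$-equation for $\varphi$ shows that $W$ is bounded as a distribution, up to the boundary, away from the corners.

In a half-plane coordinate, the even reflection of $\omega_i$ is superharmonic, with bounded Riesz mass and bounded distributional gradient. So it is locally bounded in $W^{1,3/2}$ modulo a constant. By (1.6) and Step 1 the constant is $\log\rho_*+O(1)$. In the same way, $u$ is bounded in $W^{1,3/2}$ modulo a constant on normalized interior boxes.

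*Step 3. Interior estimates.* Since $-\Delta\rho=V\rho$ with $\rho>0$, we have $\int V\varphi^2\le\int|\nabla\varphi|^2$ for compactly supported $\varphi$. So $V$ has small mass on small discs.

By the Courant–Lebesgue lemma, $\Phi$ has small oscillation on some small circle about any point. For $\Phi_1\in\mathcal P$, the function $\operatorname{dist}(\Phi,\Phi_1)-Cs\log\rho$ is $L$-subharmonic. By Proposition 4.1(3), the oscillation is therefore small inside the circle. Test $L\operatorname{dist}^2\ge2|d\Phi|^2-CsV$ against a cutoff, and recall that the mean of a positive superharmonic function is comparable to its infimum. It follows that $|d\Phi|^2$ also has small mass on small discs.

By (1.5) and the Brezis–Merle inequality, $e^{u-\bar u}$ is bounded in $L^4$, where $\bar u$ is the mean of $u$. If $B_R$ meets the box, it fills a definite part of a slightly larger one. Then $\int V\le C$ and Jensen's inequality bound $\lambda(\operatorname{tr}\Phi)^s\rho_*^{-\kappa}e^{\bar u}$. Thus $V$ is bounded in $L^4$. Elliptic estimates for $\rho$, then $\Phi$, then $u$, prove (2).

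*Step 4. Edge estimates.* Let $\nu$ be the Riesz measure of the reflected $\omega_i$, and let $x_0$ be on the edge. Then
$$\omega_i(x)-\log\rho_*\ge\frac{\nu(B(x_0,t))}{2\pi}\log\frac1{|x-x_0|+t}-C .$$
But $\int e^{\omega_i}dx=\int\sigma\lesssim\rho_*$. So there are uniform $t,\theta>0$ with $\nu(B(x_0,t))\le2\pi(1-\theta)$. By the Brezis–Merle inequality, $e^{\omega_i}/\rho_*$ is bounded in $L^p$ for some $p>2$. Also $\gamma_i$ has bounded Dirichlet integral, so the Moser–Trudinger inequality applies to it. Since $w=\omega_i-\gamma_i$, this proves (3).

*Step 5. Total mass.* By (1) and (5.1), most of the arcs in Step 1 satisfy
$$\int_{\text{arc}}\big(\rho|d\Phi|+|\nabla\rho|\big)\lesssim\rho_* .\tag{5.4}$$
For $a\ne b$ put $\psi_{ab}=\log(|v_a|_G|v_b|_G/\rho)$. Then
$$L\psi_{ab}\ge(1-2/k-Cs)V,\tag{5.5}$$
and the coefficient is positive because $k\ge3$. By admissibility, $\psi_{ab}$ has no flux through $I_a$ or $I_b$.

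About each corner, all but boundedly many dyadic annuli contain no corner. Hence $D$ is covered by boundedly many boxes and boundedly many half-annuli whose dyadic enlargements contain no corner. The ends of such a half-annulus lie on edges $I_a$ and $I_b$. Integrate (5.5) between arcs satisfying (5.4), using $-\gamma_a$ instead if $a=b$. Each piece of the covering then has mass $\lesssim\sup\rho_*$, the supremum being over frames. Since $\mu(D)=1$, this proves (4). ∎

## 6. Proof of Theorem 1

Use the frames of Proposition 5.1(4), and pass to a subsequence in which the subpolygon is fixed and the corners converge. Call an edge *surviving* if its limiting length is positive. A surviving edge has flux bounded below, so its $c_i$ vanishes for large $j$.

*Step 1. The limit.* Choose $A_j\in SL(k,\mathbb R)$ with $\Phi_j^{A_j}(0)=\mathrm{Id}$. By Proposition 5.1(2), we may assume that $\rho_j$, $\Phi_j^{A_j}$ and $w_j-w_j(0)$ converge in $C^1_{loc}$. The limit $\rho$ is the Green potential of a density $\mu$ of mass $\mathsf m\in(0,1]$, and the limit map is harmonic. The discs $B_R$ converge to a set $K$, which is $D$ or a horodisc.

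On $B_R$ the factor $(\operatorname{tr}\Phi_j)^s$ is constant up to $1+o(1)$. Its product with $\lambda_je^{2w_j(0)}$ is bounded above and below. So by Proposition 5.1(3), $V_j$ is locally bounded in $L^q$ along the surviving edges. There $\rho_j$ is bounded in $W^{2,q}$, and $\sigma_j\to\sigma$ in $L^1_{loc}$.

In the limit $V\lesssim y^{-2/q}$, by the gradient bound for $w$. Iterating the boundary estimate for $-\Delta\rho=V\rho$ gives $\rho\lesssim y$. So $\mu$ is regular along the open edges. Also $y^2e_i\to0$ there, since $e_i$ is integrable and the rescaled gradients are equicontinuous.

Put a limiting corner at $0$ in the half-plane, and let $\rho_l=\rho(2^{-l}i)$. By Proposition 5.1(2),
$$\rho_l\approx\int\frac{2^{-l}y}{(2^{-l}+|z|)^2}\,d\mu,\qquad\text{hence}\qquad\sum_l\rho_l<\infty .\tag{6.1}$$
So each corner is surrounded by small arcs on which the integral in (5.4) tends to zero.

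*Step 2. The matrices $A_j$ are bounded.* For surviving edges, $|A_j^{-1}v_i|\approx e^{w_j(0)}$. Suppose a covector $\eta\neq0$ annihilates all their limiting directions. In the limit, $\psi=\log|\eta|_{G^{-1}}$ satisfies $L\psi\ge V/k$. The derivative of $\log|\eta|_{\Phi^{-1}}$ along $X_i$ is $1/k$, so $|\nabla\psi|^2\lesssim e_i$. Thus $\psi$ has no flux through the edges or the corners. This gives $\mathsf m=0$, which is false.

So the limiting directions span. Choose $k$ independent ones. Since $A_j$ preserves determinants, $w_j(0)$ is bounded, and then so is $A_j$. We may therefore drop $A_j$. The surviving vectors form a subpolygon with a marking $\tau$. Moreover $(\operatorname{tr}\Phi_j)^s\to1$ and $\lambda_j\to\lambda>0$, with
$$V=\lambda e^{2w}1_K,\qquad\log\lambda\le F_0 .$$
Equation (1.5) passes to the limit. So does (1.6), by convergence of traces.

*Step 3. Edges.* On a vertical line approaching $I_i$, parametrized by $\log(1/y)$, the velocity of $\Phi$ is $-X_i+o(1)$. A model is an exact trajectory of $-X_i$, and this flow does not increase distances. So $\mathsf d(\Phi_p,\Phi)=o(\log1/y)$. By (1.3) the distance is locally bounded. By Lemma 2.1, $\Phi$ is admissible along the open edges.

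*Step 4. Corners.* At a corner between $I_a$ and $I_b$ we have $L\psi_{ab}\ge0$. Let $C_0$ bound $\psi_{ab}$ on a fixed semicircle about the corner. Test against $\min((\psi_{ab}-C_0)_+,1)$ between that semicircle and the small arcs of Step 1. This gives $\psi_{ab}\le C_0$ near the corner.

Apply Proposition 5.1(3) in the frame centred at $2^{-l}i$. On the half-annulus $r\approx2^{-l}$, the $L^q$-mean of $r^2e^{2w}$ is
$$\lesssim|v_a|_G|v_b|_G(2^{-l}i)\lesssim\rho_l .$$
As in Step 1, $\rho\lesssim\rho_l\,y/r$ there, so the half-annulus has mass $\lesssim\rho_l^2$. Put $U_N=2^N\rho_N$. Formula (6.1) gives $\rho_l\lesssim2^{l-N}\rho_N$ for $l>N$, and then
$$U_N\le C(l_0)+C\sum_{l_0\le l\le N}2^l\rho_l^2+C\sum_{l>N}2^{2N-l}\rho_l^2\le C(l_0)+C\Big(\sum_{l\ge l_0}\rho_l\Big)\max_{l_0\le l\le N}U_l .$$
Taking $l_0$ large shows that $U_N$ is bounded. Hence $\rho\lesssim y$ and $V\lesssim y^{-2/q}$ up to the corner, and $\mu/\mathsf m$ is regular.

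The supremum estimate on half-annuli gives $\mathsf d(\Phi_p,\Phi)\lesssim\log(1/r)$. In $\mathbb R^3$ a point is removable for a subsolution of this growth. So the distance is bounded and $\Phi$ is admissible.

The limit $u$ differs from the function defined in Section 2.2 by a harmonic function. That function vanishes on the edges and has logarithmic growth, so it is zero.

*Step 5. No mass and no edge is lost.* Dividing $\mu$ by $\mathsf m$ leaves $V$ unchanged and multiplies $e^{2w}$ by $\mathsf m^{-2/k}$. By Proposition 3.3,
$$F_0\le\mathcal F(\tau,\mu/\mathsf m,\Phi)=\log\lambda+\tfrac2k\log\mathsf m\le F_0 .$$
Therefore $\mathsf m=1$ and $\log\lambda=F_0$. By the strict inequality in Proposition 3.3, the subpolygon is the full polygon.

*Step 6. The constraint disappears.* In the original coordinates, let $\nu_j=(1-R)\mu_j|d\zeta|$ on $\partial B_R$. By Proposition 5.1(2), its mass on an arc of hyperbolic length one is comparable to the $\mu_j$-mass of a unit neighbourhood of that arc. Since $\mathsf m=1$, these masses are concentrated at bounded hyperbolic distance from the centre of our frame.

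If $K$ were a horodisc, a subsequence of $\nu_j$ would converge to a nonzero point mass on the unit circle. But (4.1) at $z=0$ says $\int\zeta^{-1}d\nu_j=0$. Hence $K=D$, and the total mass of $\nu_j$ tends to zero. By (4.1), $y^2|Q_j|$ is bounded by a multiple of that mass at points of $B_R$ at hyperbolic distance at least one from $\partial B_R$. So $Q=0$ in the limit.

Now (1.4) holds, and Proposition 2.2 gives a smooth Einstein metric on $M(v)$. It has Einstein constant $\lambda/k$ and volume $(2\pi)^k/\lambda$. After rescaling to $\operatorname{Ric}=(k+1)g$, the volume is
$$(2\pi)^k\big(k(k+1)\big)^{-n/2}e^{kF_0/2}.$$
Lemma 3.1 gives the stated bound. ∎

## 7. Consequences

Suppose the $v_i$ generate $\mathbb Z^k$. Then $M(v)$ is the quotient of the 2-connected manifold $M(e_1,\dots,e_m)$, built from the standard basis of $\mathbb Z^m$, by a free action of $T^{m-k}$. So it is simply connected and $H_2=\mathbb Z^{m-k}$. Its tangent bundle is stably the sum of the $m$ associated line bundles. Hence it is spin exactly when some linear form modulo 2 equals one on every $v_i$.

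**Example 7.1.** Let $k\ge3$, $b\ge1$ and $l=k+b-2$. Take, in cyclic order,
$$v_i=\Big(1,i,\binom i2,\dots,\binom i{k-1}\Big)\quad(0\le i\le l),\qquad v_{l+1}=(\varepsilon,1,N,0,\dots,0),$$
where $\varepsilon\in\{0,1\}$ and $N-\binom l2$ is prime to $l-1$.

The vectors $v_0,\dots,v_{k-1}$ form a basis of $\mathbb Z^k$. In each adjacent pair, one vector has first entry one and the other is primitive modulo it. So the pair extends to a basis. The first three coordinates show that any three of the vectors are independent when $N$ is large.

The manifold has $b_2=b$, and it is spin exactly when $\varepsilon=1$. Some coordinate of $v_{l+1}$ in the basis $v_0,\dots,v_{k-1}$ is unbounded as $N\to\infty$. So the volumes of the Einstein metrics of Theorem 1 tend to zero.

*Proof of Theorem 2.* The manifolds in the statement are determined up to diffeomorphism by $b_2$ and by whether they are spin. This is due to Smale and Barden in dimension five [Ba], and to Oh in dimension six [Oh1]. For $b_2=0$ they are $S^5$ and $S^3\times S^3$.

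For $b_2>0$, Example 7.1 gives infinitely many Einstein metrics on each, with a fixed Einstein constant and volumes tending to zero. The normalized total scalar curvature is locally constant on the moduli space [Be, 12.52]. So these metrics lie in infinitely many components. ∎

*Proof of Theorem 3.* The first assertion is Example 7.1. For the second, apply Theorem 1 to the standard basis of $\mathbb Z^m$. By [McG], $M(e_1,\dots,e_m)$ is the stated connected sum. ∎

**Remark 7.2.** General position is sufficient but not necessary, as the product metric on $S^2\times S^3$ shows. We do not know whether the invariant Einstein metric is unique. Simply connected 5-manifolds with torsion in homology have no effective $T^3$-action, and are not reached by this method.
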